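# Mott's Law as an Upper Bound on Transport in the Disordered Hubbard Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that strongly disordered lattice fermions at positive density, with the Hubbard interaction treated exactly, transport charge no faster than Mott's law of variable range hopping allows. In any dimension $d$ and for any $\gamma<1/(d+1)$, the thermal mean square displacement per site stays polynomial in the inverse temperature $\beta$ up to time $\exp(\beta^\gamma)$. This gives stretched exponential bounds with Mott's exponent on the finite-time Green-Kubo conductivity and on the Drude weight. The result holds as $\beta\to\infty$ at fixed couplings when the disorder contains an arbitrarily weak generic component. Without that component it holds down to temperatures which are stretched exponentially small in the disorder strength.

## 1. Introduction

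This note concerns charge transport in the disordered Hubbard model without a mean field approximation. Matos and Schenker [MS] proved dynamical localization for this model within Hartree-Fock theory, at large disorder and for interactions which are weak compared to the temperature. Their result is about an effective one-particle operator, under which electrons cannot exchange energy. The question behind it goes back to Fleishman and Anderson [FA]: how much conduction can the true interaction produce in an Anderson insulator at low temperature?

We prove that it produces no more than Mott's law,
$$\sigma\approx\exp\big(-(T_0/T)^{1/(d+1)}\big),$$
up to an arbitrarily small loss in the exponent. Theorem 1 gives this bound as $T\to0$, with the interaction and the disorder fixed and the volume arbitrary. Theorem 3 adds reservoirs which assist the hopping. Theorem 4 treats the Hubbard model with potential disorder only, in a wide window of temperatures.

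### 1.1. Discussion of the results and main obstacles

Mott's argument needs the following picture. Regions where a charge can be added or removed at energy cost $\Delta$ have density of order $\Delta$, they are roughly independent, and tunneling between them is exponentially small. For an interacting Hamiltonian there are two obstacles to this picture.

First, there is no spectral gap, and a local diagonalization at all energies is not expected for $d\ge2$. We remove the resonant terms at high energy by *adding positive operators which annihilate the ground states*. Such operators leave the ground state energy unchanged and barely affect the Gibbs state. Second, the effective Hamiltonians obtained in this way depend on the disorder in a non-local and discontinuous fashion. We never differentiate them. A Wegner estimate for arbitrarily many regions at once follows instead from the variational principle for the original Hamiltonian.

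The results have three limitations. They are upper bounds only. As in [DH], they concern the Green-Kubo integral up to a long but finite time, and its infinite-time limit is not controlled. Finally, the limit $T\to0$ uses the generic couplings of section 2.2, which in particular break spin rotation symmetry. We do not reach this limit without them.

### 1.2. Variable range hopping

Mott's law was proposed in [Mo] and related to percolation in [AHL]. It has been proved for random walks and resistor networks in which the hopping rates are postulated [FSS, FM, Fa]. We know of no earlier bound with Mott's exponent for an interacting random Hamiltonian at fixed coupling. For $d\geq 2$ the exponent is the predicted one when the electrons can exchange energy with a bath, as in theorem 3. For the isolated system, [FA, GMP, BAA] predict even slower transport.

### 1.3. Background on localization for interacting systems

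Localization is known for finitely many particles [CS, AW] and within Hartree-Fock theory [Du, MS]. In one dimension there are many-body results for quasi-periodic fermions [Ma], for the XXZ chain at bounded energy [EK] and for strongly disordered chains [Im, DGHP]. The bounds of [DH, MLL] hold in any dimension, on time scales which diverge as the effective hopping tends to zero. Here the hopping is fixed and the small parameter is the temperature. Grover [Gr] recently proved insulating behavior for the half-filled Hubbard model at strong repulsion, where there is a charge gap.

Several of our tools are standard. The geometry of the multiscale analysis is that of Fröhlich and Spencer [FS]. Energy filters with almost exponential tails are due to Hastings [Ha], and iterated quasi-local rotations appear in [BHM]. Our normal form is a relative of the prethermal one in [ADHH], built by analytic adiabatic switching as in [Ne]. Concavity in the random couplings is used in the spirit of Aizenman and Wehr [AWe].

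## 2. Definitions and Statement of the Main Results

### 2.1. Notation

Let $\Lambda\subset\mathbb Z^d$ be a finite cube, with the maximum norm $|\cdot|$. We write $B(x,r)$ and $B(Y,r)$ for the points of $\Lambda$ within distance $r$ of $x$ or of $Y$. The *$r$-components* of a set are the classes of its points joined by chains in the set with steps of length at most $r$.

The algebra $\mathfrak A_X$ is generated by the fermion operators $c_{x\sharp}$, with $x\in X$ and $\sharp\in\{\uparrow,\downarrow\}$. We identify it with the matrices on the Fock space of $X$. Put $n_x=n_{x\uparrow}+n_{x\downarrow}$, $\mathcal N_f=\sum_x f(x)n_x$ and $\mathcal N_X=\sum_{x\in X}n_x$. An operator is *neutral* if it commutes with $\mathcal N_\Lambda$. Neutral elements of $\mathfrak A_X$ commute with $\mathfrak A_{\Lambda\setminus X}$. All terms in Hamiltonians will be neutral and self-adjoint. Their eigenvectors are chosen normalized and with definite particle number, and all choices are made measurably.

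The notation $A\in_\delta\mathfrak A_X$ means that $A$ is within norm distance $\delta$ of $\mathfrak A_X$. The trace-preserving conditional expectation $\mathcal E_X$ onto $\mathfrak A_X$ is a contraction which preserves neutrality and self-adjointness, and $\mathcal E_X\mathcal E_Y=\mathcal E_{X\cap Y}$, see [NSY, Section 4]. Thus $A\in_\delta\mathfrak A_X$ implies $\|A-\mathcal E_XA\|\le2\delta$.

For a Hamiltonian $K$ we put
$$\varrho_K=e^{-\beta K}/\operatorname{Tr}e^{-\beta K},\qquad\langle A\rangle_K=\operatorname{Tr}\varrho_KA,\qquad\|A\|_K=\langle A^*A\rangle_K^{1/2}.$$
Constants $C,c>0$ depend only on $d$ and may change from line to line.

### 2.2. Definition of the operators

For each nonempty nearest-neighbor connected set $X$, fix a Hilbert-Schmidt orthonormal basis $\mathcal B_X$ of the real space of neutral self-adjoint elements of $\mathfrak A_X$. Define
$$
H=-\sum_{x\sim y,\ \sharp}c^*_{x\sharp}c_{y\sharp}+\sum_x\big((\lambda\omega_x-\mu)n_x+g\,n_{x\uparrow}n_{x\downarrow}\big)+\sum_{X\subset\Lambda}\nu^{|X|}\sum_{O\in\mathcal B_X}\xi_{X,O}\,O,\tag{2.1}
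$$
where the first sum is over ordered pairs of nearest neighbors and:

- $(A_1)$ The $\omega_x$ are independent and identically distributed, with a bounded density $\rho$.
- $(A_2)$ The $\xi_{X,O}$ are uniform on $[-1,1]$, independent of each other and of $\omega$, and $0\le\nu\le1/(100d)$.

**Remark.** For $\nu=0$ this is the Hubbard Hamiltonian whose Hartree-Fock approximation is studied in [MS]. For $\nu>0$, every coupling allowed by charge conservation has a small random part. The term indexed by $X$ has norm at most $(4\nu)^{|X|}$, and a site lies in at most $(2de)^n$ connected sets of size $n$. Hence the terms through a given site with $|X|\ge n$ have total norm at most $Ce^{-n}$.

Let $A(t)=e^{itH}Ae^{-itH}$, $\mathbf X=\sum_xx\,n_x$ and $\mathbf J=i[H,\mathbf X]$. The mean square displacement per site and the Green-Kubo conductivity at time $t$ are
$$
M_\Lambda(t)=\frac{\big\langle(\mathbf X(t)-\mathbf X)^2\big\rangle_H}{|\Lambda|},\qquad
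\sigma_\Lambda(t)=\frac{\beta}{2d|\Lambda|}\int_{-t}^t\Big(1-\frac{|s|}t\Big)\langle\mathbf J(s)\cdot\mathbf J\rangle_H\,ds=\frac{\beta M_\Lambda(t)}{2d\,t}.
$$

### 2.3. Main Theorems

**Theorem 1.** *Let $d\ge1$, $g\in\mathbb R$, and assume $(A_1)$–$(A_2)$ with $\nu>0$. There is $\lambda_0=\lambda_0(d,g,\nu,\|\rho\|_\infty)$ with the following property. For $\lambda>\lambda_0$ and $0<\gamma<\frac1{d+1}$ there is $\beta_0$ such that*
$$
\mathbb E\,M_\Lambda(t)\le\beta^{C}\big(1+t^2e^{-2\beta^\gamma}\big)\tag{2.2}
$$
*for all $\beta>\beta_0$, $t\ge0$, $\mu\in\mathbb R$ and all cubes $\Lambda$.*

**Corollary 2.** *Under the same conditions, $\sup_\Lambda\mathbb E\,\sigma_\Lambda(t)\le\beta^C/t$ for $0<t\le e^{\beta^\gamma}$. In particular the conductivity at time $e^{\beta^\gamma}$ and the Drude weight $\limsup_{t\to\infty}\sup_\Lambda t^{-1}\mathbb E\,\sigma_\Lambda(t)$ are both at most $\beta^Ce^{-\beta^\gamma}$.*

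Next, attach to each site a finite-dimensional reservoir with an arbitrary non-random Hamiltonian $h^{\rm res}_x$. Let $\Psi_x$ be non-random neutral self-adjoint operators acting on the electrons and reservoirs in $B(x,1)$.

**Theorem 3.** *There is $a=a(d,\gamma)$ such that theorem 1 holds for $H+\sum_x(h_x^{\rm res}+\Psi_x)$ whenever $\|\Psi_x\|\le\beta^{-a}$. The constants do not depend on the dimensions or the spectra of the reservoirs.*

**Theorem 4.** *Let $\nu=0$ and $0<\gamma<\frac1{d+1}$. If $\lambda>\lambda_0(d,g,\gamma,\|\rho\|_\infty)$, then (2.2) holds, with $(\lambda\beta)^C$ in place of $\beta^C$, for all $1\le\beta\le\exp(\lambda^c)$ and all $t,\mu,\Lambda$.*

## 3. Outline of the Proof of Theorem 1

From now on we divide $H$ by $\sqrt\lambda$ and multiply $\beta$ and $t$ by $\sqrt\lambda$. Since $M_\Lambda(t)^{1/2}$ is subadditive in $t$, it suffices to show in these units that $\mathbb EM_\Lambda(t)\le\beta^C$ for $t\le e^{\beta^\gamma}$. Fix $\gamma<\gamma_1<\gamma_2<\gamma_3<\frac1{d+1}$ and set
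$$
\mathcal L=e^{\beta^{\gamma_1}},\qquad\ell=\beta^{\gamma_3},\qquad\ell_0=\log^3\beta,\qquad\Delta=\beta^{-d/(d+1)}.
$$
Here $\ell$ is the hopping length and $\Delta$ the energy window. Mott's optimization is the pair of conditions $\ell^d\Delta\ll1$ and $\beta\Delta\gg\ell$.

Fix a smooth radial function $f_0\ne0$ supported in the unit ball. For $z\in\mathbb R^d$ let $f(x)=f_z(x)=\mathcal Lf_0((x-z)/\mathcal L)$ and $\Gamma=B(z,2\mathcal L)$. In section 10 we reduce theorem 1 to the following.

**Proposition 5.** *For $t\le e^{\beta^\gamma}$ we have $\mathbb E\|\mathcal N_f(t)-\mathcal N_f\|_H^2\le\beta^C|\Gamma|$.*

To state the two main steps we need some definitions. For large $R$ and $N\ge1$ put
$$\psi_R(N)=RN(\log eN)^{\log\log R}.$$
An operator $A$ is *$R$-local at $x$* if $\|A\|\le R$ and $A\in_{e^{-N}}\mathfrak A_{B(x,\psi_R(N))}$ for all $N\ge1$. An *$R$-local Hamiltonian* is a sum $\sum_x(h_x+\Phi_x)$, possibly time dependent, with $h_x\in\mathfrak A_{\{x\}}$ of any norm and $\Phi_x$ $R$-local at $x$.

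**Proposition 6.** *There are a neutral unitary $\mathcal W$, an operator $G\ge0$ and a partition $\mathcal P$ of $\Lambda$ into blocks such that*
$$
K:=\mathcal W^*H\mathcal W+G=D+\sum_{x\in\Gamma}V_x,\qquad D=\sum_{I\in\mathcal P}h_I,\quad h_I\in\mathfrak A_I,
$$
*and the following hold with a deterministic $R_*=\beta^{o(1)}$.*

1. *$D$ is an $R_*$-local Hamiltonian, $V_x$ and $\mathcal W^*c_{x\sharp}\mathcal W$ are $R_*$-local at $x$, and $\|V_x\|\le e^{-\log^2\beta}$.*
2. *$K$ and $H$ have the same ground state energy, $\|G\|\le\beta|\Gamma|$, and*
$$\langle G\rangle_K+\|\varrho_K-\mathcal W^*\varrho_H\mathcal W\|_1\le e^{-\beta^{3/4}}.$$

A block $I$ is *active* if $I\not\subset\Gamma$, or $\operatorname{diam}I>\ell_0^2$, or $h_I$ has two eigenvectors with different particle numbers and energies within $\Delta$ of its minimum.

A random set $S$ is *$(r,p)$-sparse* if $\mathbb P(x_1,\dots,x_j\in S)\le p^j$ whenever the $x_i$ are at distance more than $r$ from each other and from $\Lambda\setminus\Gamma$. Summing over the ways to distribute the $x_i$ between two sets gives, with no independence assumption,
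$$
S\text{ is }(r,p)\text{-sparse and }S'\text{ is }(r,p^q)\text{-sparse}\ \Longrightarrow\ S\cup S'\text{ is }\big(r,2p^{q/(q+1)}\big)\text{-sparse}.\tag{3.1}
$$

**Lemma 7.** *The union of the active blocks is $(\ell,\Delta\beta^{o(1)})$-sparse.*

Given these statements, we modify $f$ so that it is constant on every block and on every cluster of active blocks. The corresponding charge is almost conserved. After a rotation it differs from $\mathcal N_f$ by an operator with normal fluctuations, and proposition 5 follows.

Sections 4 to 6 contain the deterministic tools and section 7 the Wegner estimate. Proposition 6 and lemma 7 are proved in section 8, and proposition 5 in section 9. Section 11 gives the modifications needed for theorems 3 and 4.

## 4. Locality Estimates

We use two elementary properties of $\psi_R$. For every $p$ there is $p'$ such that, for every $u>0$, all sufficiently large $R$ and all $N\ge1$,
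$$
R^p\psi_R\big(R^pN\log^2(eN)\big)\le\psi_{R^{p'}}(N),\qquad\psi_R(N)\le R^2N^{1+u}.\tag{4.1}
$$
Indeed, with $q=\log\log R$, replacing $R$ by $R^{p'}$ increases $q$ by $\log p'$, while the extra factors $(\mathrm{const}\cdot\log R)^q$ and $(q/u)^q$ are $R^{o(1)}$.

When $R$ is understood, *tame* means $R^C$-local. By (4.1), products of boundedly many operators tame at $x$, and sums of $R^C$ of them, are tame at $x$.

**Lemma 8.** *Let $A\in\mathfrak A_Y$, $\|A\|\le1$, $N\ge1$ and $r=\psi_{R^C}(N+\log|Y|)$. Let $\alpha$ be the Heisenberg evolution under an $R$-local Hamiltonian for a time $t\le RN\log^2(eN)$. Then $\alpha(A)\in_{e^{-N}}\mathfrak A_{B(Y,r)}$. Replacing the terms $\Phi_x$ with $x\notin B(Y,r)$ by other $R$-local terms changes $\alpha(A)$ by at most $e^{-N}$.*

*Proof.* Telescoping the conditional expectations gives $\Phi_x=\sum_{n\ge1}\Phi_{x,n}$, with $\Phi_{x,n}\in\mathfrak A_{B(x,\psi_R(n))}$ of norm at most $CRe^{-n}$. Extend $\psi_R$ linearly to $[0,1]$. Its inverse $w$ is subadditive because $\psi_R(N)/N$ is nondecreasing. The terms whose supports contain two given sites at distance $s$ have total norm at most $R^C(1+s)^{-d-1}e^{-w(s)/4}$.

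Remove the on-site terms by the interaction picture. The fermionic Lieb-Robinson bound [NSY, Theorem 3.1] then gives, for even $A'\in\mathfrak A_{Y'}$,
$$
\|[\alpha(A),A']\|\le C\|A'\|\,|Y|\exp\big(R^Ct-w(\operatorname{dist}(Y,Y'))/4\big).\tag{4.2}
$$
By Duhamel's formula, omitting all $\Phi_{x,n}$ with $\operatorname{dist}(x,Y)+\psi_R(n)>r$ changes $\alpha(A)$ by at most $R^C|Y|^2\exp(R^Ct-w(r/2)/8)$. This is at most $e^{-N}/2$ by (4.1), and both claims follow. ∎

In particular, evolution for a time $R^C$ preserves tameness. The loss of a power of $R$ in the range can be avoided if distances are measured with the blocks collapsed.

Given a partition $\mathcal P$, let $d_{\mathcal P}(x,y)$ be the least number of steps of length one needed to go from $x$ to $y$ when moves within a block are free. The balls $B_{\mathcal P}(x,r)\supset B(x,r)$ are unions of blocks. Let $\phi(N)=\kappa N^{1+u}$ with $\kappa\ge1$ and $0<u\le1/10$. An *$(R,\epsilon,\phi)$-system* is a partition $\mathcal P$ together with a Hamiltonian $K=D+V$ such that:

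- $D=\sum_{I\in\mathcal P}h_I$, with $h_I\in\mathfrak A_I$, is an $R$-local Hamiltonian.
- $V=\sum_{x\in\Gamma}V_x$, where $V_x$ is $R$-local at $x$, $\|V_x\|\le\epsilon$, and $V_x\in_{e^{-N}}\mathfrak A_{B_{\mathcal P}(x,\phi(N))}$ for all $N\ge1$.
- $R\ge C_u$ and $\epsilon\le R^{-C_u}$, for a sufficiently large constant $C_u=C(d,u)$.

No bound on the size of the blocks is assumed. An evolution is *admissible* if its generator at each time has the form $\pm D+\theta V$ with $|\theta|\le1$.

**Lemma 9.** *In a system, let $A$ be tame at $x$, let $N\ge\log R$, and let $\alpha$ be admissible with duration at most $R^CN\log^2(eN)$. If $A\in_{e^{-N}}\mathfrak A_{B_{\mathcal P}(x,r)}$, then $\alpha(A)\in_{4e^{-N}}\mathfrak A_{B_{\mathcal P}(x,r+C\phi(N))}$.*

*Proof.* At a cost $2e^{-N}$ we may assume $A\in\mathfrak A_{B_{\mathcal P}(x,r)}$. If $N\ge R^{C/u}$, then $\psi_{R^C}(N)\le\phi(N)$ by (4.1) with $u/2$, and lemma 8 suffices. Otherwise lemma 8 lets us discard all but $R^{C/u}$ of the $V_y$, at a cost $e^{-N}$.

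Write each remaining term as $V_y=\sum_nV_{y,n}$, where $V_{y,n}\in\mathfrak A_{B_{\mathcal P}(y,\phi(n))}$ has norm at most $C\sqrt\epsilon\,e^{-n/2}$. Expand $\alpha(A)$ in the Dyson series relative to $\pm D$. The $D$-evolution preserves the algebra of any union of blocks. Hence a nonzero nested commutator with indices $n_1,\dots,n_j$ is supported in the $\mathcal P$-ball about $x$ of radius $r+2\sum\phi(n_i)\le r+2\phi(\sum n_i)$.

The norms of all terms, weighted by $e^{\sum n_i/4}$, sum to at most $\|A\|\exp(R^{C/u}\sqrt\epsilon)\le R^C$. The terms with $\sum n_i>CN$ therefore contribute at most $e^{-N}$. ∎

## 5. A Normal Form

By Ingham's theorem [In] there are probability densities of arbitrarily small support whose Fourier transforms are $O(e^{-c|t|/\log^2(2+|t|)})$. Convolving one with the indicator of an interval, we obtain a function $\chi$ with this decay such that $\int\chi(t)e^{iEt}dt$ equals $1$ near $E=0$ and vanishes for $|E|\ge1/2$. For a Hamiltonian $\tilde K$ and $E\ge1/R$ define
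$$
\mathcal F_E(b)=\int R^{-1}\chi(t/R)\,e^{iEt}e^{it\tilde K}b\,e^{-it\tilde K}\,dt.
$$
This operator lowers the energy of $\tilde K$ by at least $E/2$. Thus it annihilates all ground states, and comparison of Boltzmann weights gives
$$
\|\mathcal F_E(b)\|_{\tilde K}\le C\|b\|\,e^{-\beta E/4}.\tag{5.1}
$$
The times $|t|>CRN\log^2(eN)$ contribute at most $e^{-N}\|b\|$ to the integral.

**Proposition 10.** *For every system there is a unitary $W$, the propagator of an admissible evolution of duration $4R^6$ and equal to $1$ if $V=0$, with the following properties.*

1. *$\tilde K:=W^*KW=D+\sum_{x\in\Gamma}Z_x$, where $Z_x$ is tame at $x$, $\|Z_x\|\le\epsilon$, and $Z_x\in_{e^{-N}}\mathfrak A_{B_{\mathcal P}(x,C\phi(N))}$ for $N\ge\log R$.*
2. *Let $b_1,b_2$ be tame at $x$, with $[D,b_i]=-E_ib_i$ and $E=E_1+E_2\ge1/R$. If $b=b_1b_2$ or $b=b_1Z_xb_2$, then $\|b-\mathcal F_E(b)\|\le e^{-3R}$.*

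*Proof.* Let $\delta=R^{-4}$, $t_0=-2R^6$ and $\theta(t)=(1+e^{-\delta(t+R^6)})^{-1}$. Solve $iU'=(D+\theta(t)V)U$ with $U(t_0)=e^{-it_0D}$, and put $W=U(0)$. The derivative of $U^*(D+\theta V)U$ is $\theta'U^*VU$. Therefore $W^*KW=D+\sum Z_x$, where
$$
Z_x=\theta(t_0)U(t_0)^*V_xU(t_0)+\int_{t_0}^0\theta'(t)U(t)^*V_xU(t)\,dt+(1-\theta(0))W^*V_xW.
$$
This is an average of admissible evolutions of $V_x$, so lemmas 8 and 9 give part 1.

For part 2, note that $e^{it\tilde K}=W^*e^{itK}W$ is admissible. We allow errors of size $R^Ce^{-R^2}$. Only the times $|t|\le R^4$ then matter in $\mathcal F_E$, and by lemma 8 we may discard all but $R^C$ of the $V_y$. So assume $\sum_y\|V_y\|\le\delta$.

For complex $s$ with $|s|\le1/\delta$, let $U_s$ solve $iU_s'=(D+\theta(t-s)V)U_s$ on $\mathbb R$, with $e^{itD}U_s(t)\to1$ as $t\to-\infty$. We have $\int|\operatorname{Im}\theta(t-s)|\,dt\le C/\delta$, so $\|U_s(t)^{\pm1}\|\le C$. Hence
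$$
Z_y(s)=\int_{\mathbb R}\theta'(t-s)\,U_s(t)^{-1}V_yU_s(t)\,dt
$$
is analytic and bounded by $C\|V_y\|$ in this disc. For real $s$ we have $U_s(t)=U_0(t-s)e^{-isD}$. It follows that $Z_y(s)=e^{isD}Z_y(0)e^{-isD}$ throughout the disc. Also $\|Z_y-Z_y(0)\|\le Ce^{-R^2}\|V_y\|$, so we may replace every $Z_y$ by $Z_y(0)$.

Now $\Omega(s)=e^{is\tilde K}e^{-isD}$ solves $\Omega'=i\Omega\sum_yZ_y(s)$, so $\|\Omega(s)^{\pm1}\|\le C$ in the disc. For $b=b_1Z_xb_2$ the function
$$
b(s):=e^{iEs}e^{is\tilde K}b\,e^{-is\tilde K}=\Omega(s)\,b_1Z_x(s)b_2\,\Omega(s)^{-1}
$$
is thus bounded there by $R^C$, and the same holds for $b=b_1b_2$. The norm of $b^{(n)}(t)$ is constant on the real axis, and by Cauchy's estimate it is at most $R^Cn!\,\delta^n$. All moments of $\chi$ of positive order vanish. Taylor's formula with $n=\lceil R\rceil$ gives
$$
\|b-\mathcal F_E(b)\|\le R^C(\delta R)^n\int|\chi(t)||t|^n\,dt\le R^C(C\delta Rn^2)^n\le R^C(C/R)^R.
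$$
Together with the earlier errors this is at most $e^{-3R}$. ∎

## 6. Freezing Gapped Blocks

The *gap* of $h_I$ is the difference of its two lowest eigenvalues, counted with multiplicity. If it is positive, $\Pi_I\in\mathfrak A_I$ denotes the ground state projection and $Q_I=1-\Pi_I$.

**Proposition 11.** *In a system, declare some blocks frozen, each with $4^{|I|}\le R$, $\operatorname{diam}I\le R$ and gap at least $1/R$. Let $\log R\le N_*\le R$. There are neutral operators $G_x\ge0$ which annihilate the ground states of $\tilde K$ and satisfy*
$$
\langle G_x\rangle_{\tilde K}\le R^Ce^{-\beta/2R},\qquad Z_x+G_x=z_x+2\sum_{I\in\mathcal I_x}Q_I+V_x'.\tag{6.1}
$$
*All these terms are tame at $x$, and $\mathcal I_x$ is a set of frozen blocks. The operator $z_x$ is supported in the unfrozen blocks of $B_{\mathcal P}(x,C\phi(N_*))$. Moreover $\|V'_x\|\le e^{-N_*}$, and $V_x'\in_{e^{-N}}\mathfrak A_{B_{\mathcal P}(x,C\phi(N))}$ for all $N\ge1$.*

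*Proof.* Let $Y=B_{\mathcal P}(x,C\phi(N_*))\cap B(x,R^C)$ and $Z=\mathcal E_YZ_x$, with $C$ such that $\|Z-Z_x\|\le e^{-2N_*}$. Let $\mathcal I_x$ be the set of frozen blocks meeting $Y$, in some order. Put $\Pi=\prod_{I\in\mathcal I_x}\Pi_I$ and $Q=1-\Pi$. Each $\Pi_I$ has rank one in $\mathfrak A_I$, so
$$\Pi(Z+ZQZ)\Pi=z_x\Pi$$
for a neutral self-adjoint $z_x$ supported in the unfrozen part of $Y$, with $\|z_x\|\le2\epsilon$. Define
$$
A=Q-QZ\Pi,\qquad T=2\sum_{I\in\mathcal I_x}Q_I-Q(1+Z-z_x)Q.
$$
Since $\sum Q_I\ge Q$, we have $T=QTQ\ge0$. Expanding $A^*A$ gives
$$
Z+A^*A+QTQ=z_x+2\sum_{I\in\mathcal I_x}Q_I.\tag{6.2}
$$

It remains to replace $A$ and $Q$ by operators which annihilate the ground states exactly. Let $e_0,e_1,\dots$ be an eigenbasis of $h_I$, starting with the ground state. For $j\ge1$ put $b_{Ij}=|e_0\rangle\langle e_j|$. Then $[D,b_{Ij}]=-E_{Ij}b_{Ij}$ with $E_{Ij}\ge1/R$. With $v_{Ij}=(\prod_{I'<I}\Pi_{I'})b_{Ij}^*$ we have $Q=\sum v_{Ij}b_{Ij}$, a sum of at most $R^C$ terms. Set
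$$
\tilde Q=\sum v_{Ij}\mathcal F_{E_{Ij}}(b_{Ij}),\qquad\tilde A=\tilde Q-\sum v_{Ij}\mathcal F_{E_{Ij}}(b_{Ij}Z_x\Pi),\qquad G_x=\tilde A^*\tilde A+\tilde Q^*T\tilde Q.
$$
Then $G_x\ge0$ annihilates the ground states, and (5.1) bounds its expectation.

Define $V_x'$ by (6.1). By (6.2) and proposition 10,
$$
\|V_x'\|\le C\|Z-Z_x\|+R^Ce^{-3R}\le e^{-N_*}.\tag{6.3}
$$
Tameness follows from lemma 8. The last claim follows from (6.3) when $N\le N_*$. When $N>N_*$, apply lemma 9 with $CN$ in place of $N$ to the integrands of the filters. All other factors are supported in $B_{\mathcal P}(x,C\phi(N_*))$, and $Z_x$ is covered by proposition 10. ∎

## 7. A Wegner Estimate for Many Blocks

**Lemma 12.** *Let $H(\xi)=H_0+\sum_{i=1}^j\xi_iO_i$ have ground state energy $E(\xi)$. Assume that $\|O_i\|\le1$ and that the $\xi_i$ are independent, with densities at most $\rho_\infty$. Let $0<\eta\le1$. Consider the event that there are $y\in\mathbb R^j$ and states $\varphi_\tau$, $\tau\in\{\pm1\}^j$, with*
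$$
\varphi_\tau(H(\xi))\le E(\xi)+j\delta,\qquad\tau_i\big(\varphi_\tau(O_i)-y_i\big)\ge\eta\quad\text{for all }\tau\text{ and }i.
$$
*Its probability is at most $(C\rho_\infty\delta/\eta^2)^j$.*

*Proof.* Necessarily $|y_i|\le1$. Rounding $y$ to $\eta\mathbb Z^j$ leaves a margin $\eta/2$ and at most $(C/\eta)^j$ values of $y$. Suppose that $\xi$ and $\xi'$ lie in the event with the same rounded $y$. Among the states belonging to $\xi$, take the one with $\tau_i$ opposite in sign to $\xi_i'-\xi_i$, and use it as a trial state for $H(\xi')$. This gives
$$
E(\xi')\le E(\xi)+j\delta+y\cdot(\xi'-\xi)-\tfrac\eta2\|\xi'-\xi\|_1.
$$
Adding the same inequality with $\xi$ and $\xi'$ exchanged yields $\|\xi'-\xi\|_1\le2j\delta/\eta$. An $\ell^1$ ball of this radius has volume $(4j\delta/\eta)^j/j!\le(4e\delta/\eta)^j$. ∎

Suppose now that for each realization of the disorder we are given a system $K=\mathcal W^*H\mathcal W+G$ with deterministic parameters. Assume that $\mathcal W$ is a neutral unitary, that $G\ge0$, and that $K$ has the same ground state energy $E_0$ as $H$. Below, $C_\nu$ depends on $d$ and $\nu$.

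**Lemma 13.** *Let $\delta\ge1/R$, $s\ge\log\lambda$ and $\epsilon\le e^{-C_\nu s}$. Fix $x_1,\dots,x_j$. Consider the event that there are distinct blocks $I_i$ of diameter at most $R$, and disjoint connected sets $X_i$ which meet $B(x_i,e^s)$ and have $|X_i|\le s$, such that:*

- *(a) $h_{I_i}$ has two eigenvectors with energies within $\delta$ of its minimum, in which the expectations of some neutral self-adjoint contraction $A_i\in\mathfrak A_{I_i}$ differ by $\zeta_i\ge e^{-s}$;*
- *(b) $\mathcal WA_i\mathcal W^*\in_{\zeta_i/8}\mathfrak A_{X_i}$;*
- *(c) $\mathcal W^*c_{y\sharp}\mathcal W\in_\epsilon\mathfrak A_{\Lambda\setminus\bigcup_{l\ne i}I_l}$ for all $y\in X_i$.*

*Its probability is at most $(e^{C_\nu s}\delta)^j$.*

*Proof.* Restrict a ground state of $K$ to the complement of $\bigcup I_i$. Take its product with one of the two eigenvectors on each $I_i$, chosen according to $\tau_i$. All factors are even states, so the product is a state.

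This replacement raises the expectation of $D$ by at most $j\delta$. By locality $\|V-\mathcal E_{\Lambda\setminus I_i}V\|\le R^C\sqrt\epsilon\le\delta$, so the expectation of $V$ changes by at most $2j\delta$. Let $\varphi_\tau(A)$ be the expectation of $\mathcal W^*A\mathcal W$ in the product state. Since $G\ge0$,
$$\varphi_\tau(H)\le E_0+3j\delta.$$

Compare $\tau=(1,\dots,1)$ with the vector obtained by flipping its $i$-th sign. By (a) and (b), the two states differ by at least $\zeta_i/2$ on the contraction $\mathcal E_{X_i}(\mathcal WA_i\mathcal W^*)$. The coefficients of this operator in $\mathcal B_{X_i}$ have $\ell^1$ norm at most $8^{|X_i|}$. Hence for some $O\in\mathcal B_{X_i}$ the two states differ on $O_i=\lambda^{-1/2}\nu^{|X_i|}O$ by at least $4\eta$, where $\eta=\frac18e^{-2s}(\nu/8)^s$.

Expand $O_i$ in monomials and use (c). It follows that $\varphi_\tau(O_i)$ changes by at most $e^{Cs}\epsilon\le\eta$ when the signs other than $\tau_i$ vary. After relabeling signs, the event of lemma 12 occurs for the $O_i$, with $3\delta$ in place of $\delta$.

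That event refers only to $H$ and to the pairs $(X_i,O_i)$, for which there are at most $e^{Csj}$ choices. For each choice we condition on the remaining random variables and apply lemma 12. ∎

## 8. Multiscale Analysis: Proofs of Proposition 6 and Lemma 7

### 8.1. The induction

Define $L_0$ by $L_0^{1.3}=\frac13\log\lambda$, so that $L_0$ is large when $\lambda$ is. With a large constant $C_0=C_0(d)$, set
$$
L_{k+1}=L_k^{3/2},\quad R_k=\exp(L_k^{1.2}),\quad N_k=L_k^{1.3},\quad\epsilon_k=e^{-N_k},\quad\phi_k(N)=C_0^kN^{1.1}.
$$
We construct sets $S_0\supset S_1\supset\cdots$ and $(R_k,\epsilon_k,\phi_k)$-systems $(\mathcal P_k,K_k)$. The blocks of $\mathcal P_k$ are the singletons outside $S_0$, the blocks removed at earlier steps, and the $L_{k+1}$-components of $S_k$.

Let $S_0$ consist of $\Lambda\setminus\Gamma$ and the sites with $|\lambda\omega_x-\mu|\le\sqrt\lambda+|g|$. At every other site the on-site Hubbard term has gap at least $1$ in our units. Let $K_0=H$. Its part $D$ consists of the on-site Hubbard terms and all terms supported outside $\Gamma$. Every other term is assigned to $V_x$ for some $x\in\Gamma$ in its support. This is a system, because $C\lambda^{-1/2}\le\epsilon_0=\lambda^{-1/3}$.

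Put $S_1=S_0$. At step $k\ge1$, we obtain $S_{k+1}$ by removing from $S_k$ the blocks $I\subset\Gamma$ with
$$
\operatorname{diam}I\le20L_k,\qquad|I|\le L_k^{1/(10d)},\qquad\operatorname{gap}(h_I)\ge1/R_k.\tag{8.1}
$$
At each step $k\ge0$ we apply propositions 10 and 11 with $N_*=N_{k+1}$, freezing all blocks outside $S_{k+1}$. We then set
$$K_{k+1}=W_k^*K_kW_k+\sum_xG_x,\qquad\mathcal W_{k+1}=W_0\cdots W_k.$$
To see that $K_{k+1}$ is a system we need a geometric fact.

**Lemma 14.** *Two points of $S_k$ at $\mathcal P_k$-distance at most $r$ lie in the same $\max(2r,L_{k+1})$-component of $S_k$.*

*Proof.* A shortest path visits each block at most once. Consider a stretch of it between two consecutive visits to $S_k$. Let $l_j$ be its number of steps plus the diameters of the blocks on it which were removed at steps $1,\dots,j$. Thus $l_0\le r$.

After leaving a block removed at step $j$, the path must cover a distance greater than $L_{j+1}$ outside $S_j$ before it returns to $S_j$. So there are at most $l_{j-1}/L_{j+1}$ such blocks, and $l_j\le(1+20L_j^{-1/2})\,l_{j-1}$. The endpoints of the stretch are therefore at distance at most $2r$. ∎

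The operator $z_x$ produced at step $k$ is supported in $S_{k+1}\cap B_{\mathcal P_k}(x,r)$, with $r=C_0^{k+1}L_{k+1}^{1.43}\le L_{k+2}/4$. Since $\mathcal P_{k+1}$ is coarser than $\mathcal P_k$, lemma 14 shows that $z_x$ belongs to a single block of $\mathcal P_{k+1}$. We add $z_x$ and the terms $2Q_I$ of (6.1) to $D$. This only increases the gaps of frozen blocks. Since $R_k^C\le R_{k+1}$, the induction closes.

Lemmas 8 and 9 also show by induction that $\mathcal W_k^*c_{y\sharp}\mathcal W_k$ is $R_k$-local at $y$, and that
$$
\mathcal W_k^*c_{y\sharp}\mathcal W_k\in_{e^{-N}}\mathfrak A_{B_{\mathcal P_k}(y,\phi_k(N))}\qquad\text{for }N\ge N_k.\tag{8.2}
$$
Finally, $K_k\ge\mathcal W_k^*H\mathcal W_k$, and the two operators have the same ground state energy.

### 8.2. Block observables in the original variables

**Lemma 15.** *Let $n\ge C$, $|Y|\le n$, and let $A\in\mathfrak A_Y$ be a contraction. Then $\mathcal W_kA\mathcal W_k^*\in_{1/n}\mathfrak A_{B(Y,r(n))}$ for every $k$, where $r(n)=\exp(C(\log n)^{12/13})$.*

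*Proof.* Suppose first that $n\le\epsilon_j^{-1/4}$. By lemma 8 with $N=N_j$, all but $nR_j^C$ terms of $V$ can be discarded in $W_jAW_j^*$ at a cost $\epsilon_j$. Duhamel's formula then gives
$$
\|W_jAW_j^*-A\|\le nR_j^C\epsilon_j\le\epsilon_j^{1/2}.\tag{8.3}
$$
These are the innermost factors in $\mathcal W_kA\mathcal W_k^*$, and omitting all of them costs at most $2n^{-2}$.

There are at most $\log n$ other indices $j$, and they satisfy $\log R_j=N_j^{12/13}\le(4\log n)^{12/13}$. Apply lemma 8 to each in turn with $N=2\log n$. Each application costs $2n^{-2}$ and enlarges the support by a distance $R_j^C\log^2n$. ∎

### 8.3. The remaining set is sparse

**Lemma 16.** *With $m=100d^3$, the set $S_k$ is $(10L_k,L_k^{-m})$-sparse.*

*Proof.* By independence, $S_0=S_1$ is $(0,C\|\rho\|_\infty\lambda^{-1/2})$-sparse for large $\lambda$. This covers $k=0,1$. For the step from $k$ to $k+1$, split $S_{k+1}$ into three sets according to the first condition of (8.1) which fails. We test each set on points $x_i$ at distance more than $10L_{k+1}$ from each other and from $\Lambda\setminus\Gamma$.

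*Large diameter.* Each $x_i$ has a partner $y_i\in S_k$ with $10L_k<|x_i-y_i|\le2L_{k+1}$. The induction hypothesis applies to all these points together. The resulting sparseness parameter is $(5L_{k+1})^dL_k^{-2m}\le L_k^{-1.9m}$.

*Large cardinality.* Let $l$ be the largest index with $L_l\le L_k^{1/(30d^2)}$, and let $r=10L_l$. If there is no such index, let $l=0$ and $r=0$. In both cases $S_l\supset S_k$ is $(r,L_k^{-2d})$-sparse. The block of $x_i$ contains $q=\lceil L_k^{1/(20d)}\rceil$ points of $B(x_i,20L_k)$ which are more than $r$ apart. The parameter is at most $((41L_k)^dL_k^{-2d})^q\le e^{-q}$.

*Small gap.* We apply lemma 13 with $\delta=1/R_k$ and $s=L_k^{1.15}$, noting that $s\geq\log\lambda$ for $k\ge1$. Let $I_i$ be the block of $x_i$ and let $A_i$ be the projection onto a lowest eigenvector of $h_{I_i}$. Then (a) holds with $\zeta_i=1$.

Put $n=L_k^{1/(10d)}$. Join the pieces of $B(I_i,r(n))$ by lattice paths to obtain a connected set $X_i\subset B(x_i,21L_k)$ with
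$$|X_i|\le n(3n)^d+20dnL_k\le s.$$
Lemma 15 gives (b). By lemma 14 the blocks $I_i$ are at $\mathcal P_k$-distance more than $L_{k+1}/2$ from each other. This exceeds $21L_k+\phi_k(N_k)$, so (8.2) gives (c). The parameter is $\exp(C_\nu L_k^{1.15}-L_k^{1.2})$.

The last two parameters are smaller than any fixed power of $1/L_k$. Two applications of (3.1) with $q=20$ show that $S_{k+1}$ is sparse with parameter $4L_k^{-1.7m}\le L_{k+1}^{-m}$. ∎

### 8.4. Proof of proposition 6

Let $k$ be maximal with $L_k^{1.2}\le\sqrt{\log\beta}$. Then $L_k\ge(\log\beta)^{1/4}$, and $R_*:=R_k^C$ is $\beta^{o(1)}$. We perform step $k$ with $N_*=\log^2\beta$, which lies between $\log R_k$ and $R_k$, and then stop. Let $\mathcal W=\mathcal W_{k+1}$. Let $\mathcal P$ consist of the frozen blocks and the $\ell_0$-components of $S_{k+1}$. Since $C\phi_k(N_*)$ and $L_{k+2}$ are at most $\ell_0/4$, lemma 14 places each $z_x$ in a single block. This proves part 1.

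At step $j\le k$ we added to $\tilde K_j$ an operator $G^{(j)}\ge0$ of norm at most $R_j^C|\Gamma|$. This lowers the partition function. The relative entropy of $\varrho_{\tilde K_j}$ with respect to $\varrho_{\tilde K_j+G^{(j)}}$ is therefore at most
$$
\beta\langle G^{(j)}\rangle_{\tilde K_j}\le\beta R_j^C|\Gamma|e^{-\beta/2R_j}\le e^{-\beta^{0.9}}.
$$
Pinsker's inequality and a sum over $j$ give part 2. ∎

### 8.5. Proof of lemma 7

Frozen blocks are inactive, since $1/R_k>\Delta$ and $20L_k\le\ell_0$.

Suppose that the block of $x$ has diameter greater than $\ell_0^2$. It then contains $\lfloor\ell_0/4\rfloor$ points of $S_{k+1}\cap B(x,\ell_0^2)$ which are more than $\ell_0\ge10L_{k+1}$ apart. Since $\ell_0\le L_k^{12}$, we have $(3\ell_0^2)^dL_{k+1}^{-m}\le e^{-1}$. By lemma 16 the union of these blocks is $(\ell,e^{-\ell_0/5})$-sparse.

Any other active block $I$ far from $\Lambda\setminus\Gamma$ has two low eigenvectors with different particle numbers. For some $y\in I$ their expectations of $A=n_y/2$ differ by $\zeta\ge\frac12(\ell_0^2+1)^{-d}$. Apply lemma 13 with $R=\beta$, $\delta=\Delta$, $s=\sqrt{\log\beta}$ and $X=B(y,r(\ell_0^{3d}))$. Here $|X|=(\log\beta)^{o(1)}\le s$, and (b) follows from lemma 15. Condition (c) follows from $R_*$-locality, because the blocks of $\ell$-separated points are at least $\ell/2$ apart. The union of these blocks is thus $(\ell,e^{C_\nu s}\Delta)$-sparse.

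We conclude by (3.1) with $q=\log\beta$. ∎

## 9. An Almost Conserved Charge: Proof of Proposition 5

Call a quantity *negligible* if it is at most $e^{-c\beta^{\gamma_2}}$. This property survives multiplication by $\mathcal L^C$.

Choose $0<u\le 1/10$ with $u+\gamma_2(1+u)<\gamma_3$. By (4.1), the Hamiltonian of proposition 6 is a system with $R=\beta$ and $\phi(N)=\beta^uN^{1+u}$. Let $W$ and $\tilde K=D+\sum Z_x$ be given by proposition 10. With $\mathcal V=\mathcal WW$ and $\tilde G=W^*GW$ we have
$$\tilde H:=\mathcal V^*H\mathcal V=\tilde K-\tilde G.$$

### 9.1. Active blocks do not percolate

A *cluster* is an $\ell$-component of the union of the active blocks. Each active block lies in one cluster. Suppose that a cluster meets $B(z,3\mathcal L/2)$ and has diameter greater than $\beta^2$. Follow a chain in it from a point $y_1$ of that ball out to distance $\beta^2/2$. Let $y_{i+1}$ be the point after the last visit to $B(y_i,\ell)$. This gives at least $2\beta$ active points which are more than $\ell$ apart, with $|y_{i+1}-y_i|\le2\ell$.

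By lemma 7, the probability of this event is at most
$$
|\Gamma|\big((5\ell)^d\Delta\beta^{o(1)}\big)^{2\beta}\le e^{-\beta}.
$$
Since $\|\mathcal N_f\|\le\mathcal L^C$, we may assume that it does not occur.

Define $F$ on each cluster and on each inactive block as the value of $f$ at one of its points. Then $|F-f|\le C\beta^2$, the function $F$ vanishes outside $\Gamma'=B(z,5\mathcal L/4)$, and $[D,\mathcal N_F]=0$.

### 9.2. The commutator with the Hamiltonian

Let $r=C\phi(\beta^{\gamma_2})$ and $Y=B_{\mathcal P}(x,r)\cap B(x,\beta^C)$. Then $Z=\mathcal E_YZ_x$ differs negligibly from $Z_x$. Inactive blocks have diameter at most $\ell_0^2$, and $2r(\ell_0^2+1)\le\ell$. Therefore all active blocks meeting $Y$ belong to one cluster. Let $F_*$ be the value of $F$ on that cluster, or $0$ if there is none. Since $Z$ is neutral,
$$
[Z,\mathcal N_F]=\sum_{I\text{ inactive},\ I\cap Y\ne\emptyset}(F|_I-F_*)\,[Z,\mathcal N_I].
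$$

For an inactive block, let $e_j$ and $b_{Ij}$ be as in section 6, and let $q_j$ be the particle number of $e_j$. Then
$$\mathcal N_I-q_0=\sum_j(q_j-q_0)\,b_{Ij}^*b_{Ij}.$$
There are at most $\exp(\log^C\beta)$ terms, and each nonzero term has $E_{Ij}\ge\Delta$. For these terms, proposition 10 and (5.1) give
$$
\|b_{Ij}\|_{\tilde K}+\|b_{Ij}Z_x\|_{\tilde K}\le Ce^{-\beta\Delta/4}+2e^{-3\beta},
$$
which is negligible. Hence $Z_x(\mathcal N_I-q_0)$ and $(\mathcal N_I-q_0)Z_x$ are both negligible in $\|\cdot\|_{\tilde K}$. Summing over $I$ and $x$, so is $[\tilde K,\mathcal N_F]$.

It remains to treat $\tilde G$. The Boltzmann weights $p_a$ of $\tilde K$ satisfy
$$|\sqrt{p_a}-\sqrt{p_b}|\le\tfrac\beta2|E_a-E_b|\max(\sqrt{p_a},\sqrt{p_b}).$$
Thus $[\mathcal N_F,\varrho_{\tilde K}^{1/2}]$ has Hilbert-Schmidt norm at most $\beta\|[\tilde K,\mathcal N_F]\|_{\tilde K}$, and
$$
\|[\tilde G,\mathcal N_F]\|_{\tilde K}\le2\|\mathcal N_F\|\big(\|G\|\langle G\rangle_K\big)^{1/2}+\beta\|G\|\,\|[\tilde K,\mathcal N_F]\|_{\tilde K}.
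$$
This is negligible by proposition 6. Since $\|[\tilde H,\mathcal N_F]\|\le\mathcal L^C$, the same proposition lets us change the Gibbs state. We conclude that
$$
\|[\tilde H,\mathcal N_F]\|_{\tilde H}\ \text{ is negligible.}\tag{9.1}
$$

### 9.3. Fluctuations of the remainder

Let $P=\mathcal V^*\mathcal N_f\mathcal V-\mathcal N_F$. We first write it as a sum of local terms.

Each factor of $\mathcal V$ is the propagator, over a time $R^C$, of an $R^C$-local Hamiltonian, where $R=R_j$ or $R=\beta$. The on-site terms commute with $\mathcal N_f$. For the other terms, neutrality gives
$$[\Phi_x,\mathcal N_f]=\sum_n[\Phi_{x,n},\mathcal N_{f-f(x)}].$$
This is tame at $x$ because $|\nabla f|\le C$. Its $n$-th summand vanishes unless the support of $\Phi_{x,n}$ meets that of $f$, so the total contribution of $x\notin\Gamma'$ is negligible.

Integrate these commutators in time, conjugate by the later factors of $\mathcal V$, and add $\mathcal N_{f-F}$. Up to a negligible error we obtain $P=\sum_{x\in\Gamma'}P_x$, with $P_x$ neutral, self-adjoint and $\beta^C$-local at $x$.

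We claim that the covariance of $P_x$ and $P_{x'}$ in $\varrho_{\tilde K}$ is negligible once $|x-x'|$ exceeds a fixed power of $\beta$. Truncate every $P_x$ and $Z_y$ to a ball of radius $\beta^C$, with error $2e^{-\beta}$ each. This changes the covariance negligibly. The blocks meeting $B(z,3\mathcal L/2)$ have diameter at most $\beta^2$. So for each truncated operator near $\Gamma'$, the union of the blocks meeting its support has diameter at most some $r_1=\beta^C$.

Let $|x-x'|>3\beta r_1$, and put
$$Z^{\rm in}=\sum_{|y-x|\le3\beta r_1}Z_y,\qquad K^{\rm out}=\tilde K-Z^{\rm in}.$$
Then $\beta\|Z^{\rm in}\|\le\beta^C\epsilon\le1/2$. With $A^{(2)}=A\otimes1+1\otimes A$, the covariance equals
$$
\big(\operatorname{Tr}e^{-\beta\tilde K}\big)^{-2}\operatorname{Tr}\Big(e^{-\beta\tilde K^{(2)}}(P_x\otimes1-1\otimes P_x)(P_{x'}\otimes1)\Big).
$$
Expand the last exponential in powers of $(Z^{\rm in})^{(2)}$. By Hölder's inequality for traces, the term of order $n$ contributes at most $\beta^C/n!$.

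The terms of order $n\le\beta$ vanish. To see this, fix the factors $Z_{y_1},\dots,Z_{y_n}$. Let $Y$ be the union of the blocks connected to the support of $P_x$ through the supports of these factors. Then $Y\subset B(x,(\beta+1)r_1)$. So $P_{x'}$ is supported outside $Y$, and no term of $K^{\rm out}$ couples $Y$ to its complement. The trace factorizes, and the factor belonging to $Y$ is odd under exchange of the two copies. This proves the claim.

Summing the covariances and changing the Gibbs state as before, we obtain
$$
\|P-\langle P\rangle_{\tilde K}\|_{\tilde H}^2\le\beta^C|\Gamma|.\tag{9.2}
$$
By stationarity of the Gibbs state,
$$
\|\mathcal N_f(t)-\mathcal N_f\|_H\le t\,\|[\tilde H,\mathcal N_F]\|_{\tilde H}+2\|P-\langle P\rangle_{\tilde K}\|_{\tilde H}.
$$
Proposition 5 now follows from (9.1) and (9.2). ∎

## 10. Proof of Theorem 1

Fix $t\le e^{\beta^\gamma}$ and let $m_{xy}=\operatorname{Re}\langle(n_x(t)-n_x)(n_y(t)-n_y)\rangle_H$. Charge conservation gives $\sum_ym_{xy}=0$. Hence for every real function $f$,
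$$
\|\mathcal N_f(t)-\mathcal N_f\|_H^2=-\tfrac12\sum_{x,y}(f(x)-f(y))^2m_{xy}.\tag{10.1}
$$

We need a crude bound on the range of $m_{xy}$. Expanding in eigenvectors of $H$ gives
$$
m_{xy}=-\int k(s)\big\langle\big[[H,n_x](s),n_y\big]\big\rangle_H\,ds,\qquad\int k(s)e^{iEs}ds=\frac{1-\cos Et}{E}\coth\frac{\beta E}2.
$$
Put $\Theta=t+\beta$. The last function is analytic for $|\operatorname{Im}E|\le1/\Theta$, where it is bounded by $C\Theta^2/(1+|E|)$. By the Paley-Wiener theorem, $\|e^{|s|/\Theta}k\|_{L^2}\le C\Theta^2$.

The interactions in $H$ decay exponentially, so (4.2) holds for $H$ with a linear function $w$ and a constant in place of $R$. The commutator above is thus bounded by $C\min(1,e^{C|s|-c|x-y|})$. It follows that
$$
|m_{xy}|\le C\Theta^3e^{-c|x-y|/\Theta},\qquad\sum_y|x-y|^3|m_{xy}|\le C\Theta^{d+6}\le\mathcal L.\tag{10.2}
$$

Since $f_0$ is smooth and radial, there is $c_0>0$ such that
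$$
\int_{\mathbb R^d}(f_z(x)-f_z(y))^2dz=c_0\mathcal L^d\|x-y\|_2^2+O\big(\mathcal L^{d-1}|x-y|^3\big).
$$
Apply (10.1) to the coordinate functions and to the $f_z$, and use (10.2). This gives
$$
|\Lambda|M_\Lambda(t)\le C\mathcal L^{-d}\int\|\mathcal N_{f_z}(t)-\mathcal N_{f_z}\|_H^2\,dz+C|\Lambda|.
$$
Since $\int|B(z,2\mathcal L)|\,dz=(4\mathcal L)^d|\Lambda|$, proposition 5 yields $\mathbb EM_\Lambda(t)\le\beta^C$. This proves theorem 1, and corollary 2 is immediate. ∎

## 11. Reservoirs and the Pure Hubbard Model

### 11.1. Proof of theorem 3

Let $\mathfrak A_X$ include the reservoirs at the sites of $X$, and let $\mathcal E^{\rm el}$ be the normalized partial trace over all reservoirs. The $h_x^{\rm res}$ are on-site terms, so they do not affect the locality estimates. We keep them in $D$, separately from the $h_I$. The $\Psi_x$ supported outside $\Gamma$ go into $D$, and the others into $V$.

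In proposition 11 we now take $Z=\mathcal E^{\rm el}\mathcal E_YZ_x$. Then $z_x$ acts only on the electrons, and so does $h_I$ for every block $I\subset\Gamma$. We must bound the additional error.

Let $\vartheta_0$ be twice the assumed bound on $\|\Psi_x\|$, and let $\vartheta_j\ge\vartheta_0$ bound all $\|V_x-\mathcal E^{\rm el}V_x\|$ at step $j$. If we replace $V$ by $\mathcal E^{\rm el}V$ and delete the $\Psi_x$ from $D$, then $Z_x$ and the filtered operators of section 6 act only on the electrons. By lemma 8 with $N=\log^2\beta$ and Duhamel's formula, this replacement changes them by at most $(R_j\log\beta)^C\vartheta_j$. So we may take $\vartheta_{j+1}=(R_j\log\beta)^C\vartheta_j$, and all $\vartheta_j$ are at most $\beta^{-a+o(1)}$.

The additional error in (6.3) is therefore $\beta^{-a+o(1)}$. It is harmless at the intermediate steps, where $\epsilon_j=\beta^{-o(1)}$. After the last step we have $\|V_x\|\le\beta^{-a+1}$ in place of $e^{-\log^2\beta}$. Sections 8.5 and 9 use only $\epsilon\le\beta^{-C_u}$, which holds for large $a$.

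The same comparison shows that the operators $\mathcal W_kA\mathcal W_k^*$ in sections 8.3 and 8.5 are within $\beta^{-a+o(1)}$ of electronic operators. Thus condition (b) of lemma 13 holds with the electronic part of $\mathfrak A_{X_i}$. In the proof of that lemma we replace only the state of the electrons in $I_i$. The rest of the argument is unchanged. ∎

### 11.2. Proof of theorem 4

In the units of section 3 we have $\sqrt\lambda\le\beta\le\exp(2\lambda^c)$. We perform only step $0$ of section 8.1, with $R=N_*=\log^2\beta$. If $c$ is small, then $\epsilon_0=\lambda^{-1/3}\le R^{-C}$, as required. This gives proposition 6 with $\mathcal W=W_0$ and $R_*=\log^C\beta$. The unfrozen blocks are the $\ell_0$-components of $S_0$.

The first half of the proof of lemma 7 is unchanged, since $(3\ell_0^2)^d\,C\|\rho\|_\infty\lambda^{-1/2}\le e^{-1}$. In the second half, (8.3) shows that $A=n_y/2$ satisfies
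$$\|\mathcal WA\mathcal W^*-A\|\le\lambda^{-1/6}\le\zeta/8.$$
In the proof of lemma 13 we may therefore take $O_i=n_{y_i}/2$ and $\eta=\frac1{16}(\ell_0^2+1)^{-d}$. The coupling of $O_i$ is $2\sqrt\lambda\,\omega_{y_i}$, whose density is at most $\|\rho\|_\infty$. There are at most $(3\ell_0^2)^d$ choices for each $y_i$, so lemma 12 gives the sparseness parameter $C\|\rho\|_\infty\ell_0^C\Delta$.

Thus lemma 7 holds without the variables $\xi$, uniformly in $\lambda$. Sections 9 and 10 do not use these variables, and they apply because $\beta\ge\sqrt\lambda$ is large. ∎

## References

[ADHH] D. Abanin, W. De Roeck, W. W. Ho, F. Huveneers, *A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems*, Commun. Math. Phys. 354 (2017).

[AHL] V. Ambegaokar, B. I. Halperin, J. S. Langer, *Hopping conductivity in disordered systems*, Phys. Rev. B 4 (1971).

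[AW] M. Aizenman, S. Warzel, *Localization bounds for multiparticle systems*, Commun. Math. Phys. 290 (2009).

[AWe] M. Aizenman, J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Commun. Math. Phys. 130 (1990).

[BAA] D. M. Basko, I. L. Aleiner, B. L. Altshuler, *Metal-insulator transition in a weakly interacting many-electron system with localized single-particle states*, Ann. Phys. 321 (2006).

[BHM] S. Bravyi, M. B. Hastings, S. Michalakis, *Topological quantum order: stability under local perturbations*, J. Math. Phys. 51 (2010).

[CS] V. Chulaevsky, Y. Suhov, *Multi-particle Anderson localisation: induction on the number of particles*, Math. Phys. Anal. Geom. 12 (2009).

[DGHP] W. De Roeck, L. Giacomin, F. Huveneers, O. Prosniak, *Absence of normal heat conduction in strongly disordered interacting quantum chains*, arXiv:2408.04338.

[DH] W. De Roeck, F. Huveneers, *Asymptotic quantum many-body localization from thermal disorder*, Commun. Math. Phys. 332 (2014).

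[Du] R. Ducatez, *Anderson localisation for infinitely many interacting particles in Hartree-Fock theory*, J. Spectr. Theory 8 (2018).

[EK] A. Elgart, A. Klein, *Many-body localization for the random XXZ spin chain in fixed energy intervals*, arXiv:2602.01441.

[Fa] A. Faggionato, *Mott's law for the v.r.h. random resistor network and for Mott's random walk*, arXiv:2301.06318.

[FA] L. Fleishman, P. W. Anderson, *Interactions and the Anderson transition*, Phys. Rev. B 21 (1980).

[FM] A. Faggionato, P. Mathieu, *Mott law as upper bound for a random walk in a random environment*, Commun. Math. Phys. 281 (2008).

[FS] J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Commun. Math. Phys. 88 (1983).

[FSS] A. Faggionato, H. Schulz-Baldes, D. Spehner, *Mott law as lower bound for a random walk in a random environment*, Commun. Math. Phys. 263 (2006).

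[GMP] I. V. Gornyi, A. D. Mirlin, D. G. Polyakov, *Interacting electrons in disordered wires: Anderson localization and low-T transport*, Phys. Rev. Lett. 95 (2005).

[Gr] T. Grover, *Rigorous lower bound on the Mott gap in the Hubbard model on arbitrary graphs*, arXiv:2612.19847.

[Ha] M. B. Hastings, *Quasi-adiabatic continuation for disordered systems: applications to correlations, Lieb-Schultz-Mattis, and Hall conductance*, arXiv:1001.5280.

[Im] J. Z. Imbrie, *On many-body localization for quantum spin chains*, J. Stat. Phys. 163 (2016).

[In] A. E. Ingham, *A note on Fourier transforms*, J. London Math. Soc. 9 (1934).

[Ma] V. Mastropietro, *Localization in interacting fermionic chains with quasi-random disorder*, Commun. Math. Phys. 351 (2017).

[MLL] B. T. McDonough, M. Lemm, A. Lucas, *Non-perturbatively slow spread of quantum correlations in non-resonant systems*, arXiv:2510.11831.

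[Mo] N. F. Mott, *Conduction in non-crystalline materials III*, Phil. Mag. 19 (1969).

[MS] R. Matos, J. Schenker, *Localization and IDS regularity in the disordered Hubbard model within Hartree-Fock theory*, Commun. Math. Phys. 382 (2021).

[Ne] G. Nenciu, *Linear adiabatic theory. Exponential estimates*, Commun. Math. Phys. 152 (1993).

[NSY] B. Nachtergaele, R. Sims, A. Young, *Lieb-Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems*, arXiv:1705.08553.
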